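\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\mathop{\rm div}\nolimits}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Liapunov functionals above the energy]{Liapunov functionals above the energy and H\"older continuity for the thin film Muskat problem with capillary forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The thin film approximation of the Muskat problem with gravity and capillary forces is a strongly coupled system of degenerate fourth order equations, whose energy controls the $H^1$-norm. It is shown that the energy is the endpoint of a family of stronger Liapunov functionals. For small $s>0$ and in any space dimension, a quadratic form equivalent to the squared $\dot H^{1+s}$-norm decreases along every weak solution driven by capillarity. In dimensions up to three, gravity only adds a term of lower order. As a consequence, all weak solutions of the two dimensional system are bounded and H\"older continuous for positive times, with bounds that depend on the initial data only through the mass.
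\end{abstract}

\maketitle

\section{Introduction and main results}\label{S:1}

Consider two immiscible fluids which occupy superposed layers of a porous medium above a flat impermeable bed. When the layers are thin, the Muskat problem governing their motion may be replaced by a closed system for the thickness $f\ge0$ of the lower layer and the thickness $g\ge 0$ of the upper one \cite{EMM12}. With both gravity and surface tension, this system is
\begin{equation}\label{Muskat}
\left\{
\begin{aligned}
\p_t f&=\dv\big[f\,\nabla\big(-\Delta(Af+Bg)+af+bg\big)\big],\\
\p_t g&=\dv\big[g\,\nabla\big(-\Delta(f+g)+c(f+g)\big)\big],
\end{aligned}\right.\qquad (t,x)\in(0,\infty)\times\R^2,
\end{equation}
where
\begin{equation}\label{param}
A>B>0,\qquad a,b,c\ge0,\qquad b=cB.
\end{equation}

Lauren\c cot and Matioc \cite{LM14} constructed global nonnegative weak solutions to \eqref{Muskat} from its gradient flow structure in the Wasserstein space. Their solutions are bounded in $H^1$, thanks to the energy, and square integrable in time with values in $H^2$, thanks to the Boltzmann entropy. In one space dimension, the energy bound already makes the solutions bounded and H\"older continuous, see \cite{Ma12}. In the physical dimension two, it just fails to do so. The available estimates exclude neither an infinite thickness nor a discontinuity of the interfaces, and they do not show that the wetted regions $\{f>0\}$ and $\{g>0\}$ are open. More is known near positive constant states \cite{BG19,EM13}. In the absence of surface tension, the system is of second order, and bounded solutions were obtained in \cite{LM22,LM23} by means of infinitely many Liapunov functionals containing no derivatives.

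The same barrier is met in the theory of the thin film equation
\begin{equation}\label{TFE}
\p_t v+\dv\big(v^n\nabla\Delta v\big)=0\quad\text{in }(0,\infty)\times\R^d,
\end{equation}
whose case $n=1$ is contained in \eqref{Muskat}. This theory rests on the energy $\int|\nabla v|^2dx$ and on the entropies $\int v^{m}dx$, see \cite{BBD95,BF90,BP96,DGG98,MMS09}. For $d=1$, some weighted energies $\int v^{-m}|\p_xv|^2dx$ are dissipated as well \cite{JM06,La05}, but they still involve only one derivative. The work closest to this paper is that of Cornalba, Fischer, and Maringov\'a Kokavcov\'a \cite{CFM25}. By a hole-filling argument, they prove that energy dissipating solutions to \eqref{TFE} are H\"older continuous when $d=2$ and $2-\sqrt{4/5}<n<3$, and they thereby settle the long-standing question of boundedness in that range. Their result covers neither linear mobilities nor systems. For \eqref{Muskat} there is the additional difficulty that the two mobilities may have unrelated sizes at the same point, so that no single time scale is attached to a given length scale.

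We take a different route and show that the energy can be replaced by a Liapunov functional with strictly more derivatives. To our knowledge, such a functional is new also for the single equation \eqref{TFE} with $n=1$, even when $d=1$. The argument does not depend on the dimension or on the number of layers, and we present it for the system
\begin{equation}\label{Sys}
\p_tu_i=\kappa_i\dv\big[u_i\nabla\big(p_i+(\bG u)_i\big)\big],\qquad p:=-\bA\Delta u,\qquad 1\le i\le N,
\end{equation}
in $(0,\infty)\times\R^d$, with unknown $u=(u_1,\dots,u_N)$. Here $\kappa_i>0$, the matrix $\bG$ is symmetric with norm $\gamma$, and $\bA$ is a symmetric positive definite matrix whose inverse $(\beta_{ij})$ satisfies
\begin{equation}\label{dom}
\lambda:=\min_{1\le i\le N}\Big(\beta_{ii}-\sum_{j\ne i}|\beta_{ij}|\Big)>0.
\end{equation}
The system \eqref{Muskat} has this form for all parameters obeying \eqref{param}. Indeed, with $\theta:=\sqrt{B/A}\in(0,1)$, one takes
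\begin{equation}\label{dict}
u=(\sqrt A f,\sqrt Bg),\quad \kappa=\Big(\sqrt A,\frac1{\sqrt B}\Big),\quad
\bA=\begin{pmatrix}1&\theta\\ \theta&1\end{pmatrix},\quad
\bG=\begin{pmatrix}a/A&c\theta\\ c\theta&c\end{pmatrix},
\end{equation}
and then $\lambda=1/(1+\theta)$.

By a \emph{weak solution} to \eqref{Sys} we mean a function $u\in C([0,\infty);L_2)$, $u\not\equiv0$, with nonnegative components, such that, for every $T>0$,
\begin{equation}\label{W1}
u\in L_\infty(0,T;L_1\cap H^1)\cap L_2(0,T;H^2),
\end{equation}
and there are vector fields $w_i\in L_2((0,T)\times\R^d;\R^d)$ with
\begin{equation}\label{W2}
\p_tu_i=\kappa_i\dv(\sqrt{u_i}\,w_i),\qquad
\sqrt{u_i}\,w_i=\nabla(u_ip_i)-p_i\nabla u_i+u_i\nabla(\bG u)_i
\end{equation}
in the sense of distributions. We always choose $w_i=0$ on $\{u_i=0\}$. No energy or entropy inequality is assumed. According to \cite[Theorem~1.1]{LM14}, the system \eqref{Muskat} has a weak solution in this sense whenever the initial data are probability densities in $H^1(\R^2)$ with finite second moment. Since $\sqrt{u_i}\,w_i\in L_2(0,T;L_1)$, the mass
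\[
M:=\sum_{i=1}^N\|u_i(t)\|_1>0
\]
of a weak solution does not depend on $t$.

Writing $\nabla u\cdot\bA\nabla v:=\sum_{i,j}\bA_{ij}\nabla u_i\cdot\nabla v_j$, we define the energy $\E$ and, for $s\in(0,1)$, the functionals $\E_s$ with values in $[0,\infty]$ by
\[
\E(u):=\frac12\int\big(\nabla u\cdot\bA\nabla u+u\cdot\bG u\big)dx,\qquad
\E_s(u):=\frac12\int|\xi|^{2+2s}\,\overline{\hat u(\xi)}\cdot\bA\hat u(\xi)\,d\xi,
\]
where $\hat u$ is the unitary Fourier transform of $u$. For \eqref{Muskat}, $\E$ is the energy used in \cite{LM14} and
\[
\E_s=\frac{A-B}2\,\|f\|_{\dot H^{1+s}}^2+\frac B2\,\|f+g\|^2_{\dot H^{1+s}}.
\]
We also need the Gagliardo seminorm of order $\sigma\in(0,1)$ and the length $R(t)$ given by
\[
|F|_{\sigma,3}^3:=\int\frac{\|F(\cdot+h)-F\|_3^3}{|h|^{d+3\sigma}}\,dh,\qquad
R(t):=\min\big\{(Mt)^{1/(d+4)},\gamma^{-1/2}\big\},
\]
with $\gamma^{-1/2}:=\infty$ if $\gamma=0$.

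\begin{thm}\label{MT1}
Assume \eqref{dom}, and let $\bG=0$ if $d\ge4$. There are $s_0\in(0,1/4]$ and $C_0\ge1$, depending only on $d$, $N$, $\bA$, and $\kappa$, such that the following holds for every weak solution $u$ to \eqref{Sys}, every $s\in(0,s_0]$, and all $0\le t_1<t_2$.
\begin{itemize}
\item[$(i)$] $u\in C([0,\infty);H^1)\cap L_3(0,t_2;W^2_3)$ and
\begin{equation}\label{EE}
\E(u(t_2))+\sum_{i=1}^N\kappa_i\int_{t_1}^{t_2}\|w_i\|_2^2\,dt=\E(u(t_1)).
\end{equation}
\item[$(ii)$] We have
\begin{equation}\label{Lia}
\begin{aligned}
\E_s(u(t_2))&+\frac{s}{C_0}\int_{t_1}^{t_2}|D^2u|_{2s/3,3}^3\,dt\\
&\le\E_s(u(t_1))+C_0\gamma^s\int_{t_1}^{t_2}\big(\|D^2u\|_3^3+\gamma^3\|u\|_3^3\big)dt.
\end{aligned}
\end{equation}
In particular, $\E_s$ is a Liapunov functional when $\bG=0$.
\item[$(iii)$] For every $t>0$, $u(t)$ belongs to $H^{1+s}$ and
\begin{equation}\label{smooth}
\E_s(u(t))\le C_0M^2R(t)^{-d-2-2s}.
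\end{equation}
\end{itemize}
\end{thm}

In two dimensions, any gain over $H^1$ yields continuity.

\begin{thm}\label{MT2}
Assume \eqref{dom} and let $d=2$. There are $\alpha\in(0,1)$ and $C_1>0$, depending only on $N$, $\bA$, and $\kappa$, such that every weak solution $u$ to \eqref{Sys} is continuous in $(0,\infty)\times\R^2$ and satisfies
\begin{equation}\label{Linf}
\|u(t)\|_\infty\le C_1\big(M^{2/3}t^{-1/3}+\gamma M\big),
\end{equation}
\begin{equation}\label{Hold}
|u(t',y)-u(t,x)|\le \frac{C_1M}{R(t)^2}\left[\frac{|x-y|}{R(t)}+\Big(\frac{M(t'-t)}{R(t)^6}\Big)^{1/5}\right]^\alpha
\end{equation}
for $0<t\le t'$ and $x,y\in\R^2$. In particular, under \eqref{param}, every weak solution $(f,g)$ to \eqref{Muskat} is bounded and H\"older continuous on $[\delta,\infty)\times\R^2$ for each $\delta>0$, with an exponent depending only on $A$ and $B$.
\end{thm}

Let us describe the proof when $N=1$, $\bA=\kappa_1=1$, and $\bG=0$. The monotonicity of $\E_s$ then amounts to the inequality
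\[
\int u\,\nabla p\cdot\nabla(-\Delta)^sp\,dx\ge0,\qquad p=-\Delta u,\quad u\ge0.
\]
It is trivial for $s=0$, but the weight $u$ may vanish on open sets, and weighted estimates for singular integrals are not available to perturb it. We write $(-\Delta)^s$ as an average of the operators $1-S_r$, where $S_r=(1-r^2\Delta)^{-1}$, and use the identity
\[
\int u\nabla p\cdot\nabla(p-S_rp)\,dx=\int u\big(|\nabla(p-S_rp)|^2+r^2|D^2S_rp|^2\big)dx-\frac{r^2}2\int\Delta u\,|\nabla S_rp|^2dx.
\]
The last term is the flux of energy through the scale $r$. At a fixed scale it cannot be treated as a small error, since it cancels the positive terms exactly for the stationary solution $(x_1)_+^2$. It does become small after integration with respect to $r^{-1-2s}dr$. The reason is that the dissipation sees all scales below $r$, which produces a factor $1/s$, whereas the flux only sees scales close to $r$ and the region where the equation degenerates at scale $r$. The heart of the proof is that this region shrinks geometrically as $r$ decreases, up to terms which again live near the scale $r$. This follows from an elementary inequality for second differences of nonnegative functions, see Lemma~\ref{L:por}.

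Several ideas used below come from elsewhere. Lemma~\ref{L:Bernis} is an inequality of the type introduced by Bernis \cite{Be96}. Its multidimensional version due to Gr\"un \cite{Gr01} concerns a single function and does not reach $n=1$, so we give a proof. The approximation in Lemma~\ref{L:moll} is the commutator argument of DiPerna and Lions \cite{DL89}, and energy balances at a given scale are familiar from \cite{CET94}. Lemma~\ref{L:por} was suggested by the porosity of the free boundary in obstacle problems \cite{KKPS00}. The gain of a small exponent is in the spirit of Gehring's lemma \cite{Ge73} and of its counterpart for differentiability \cite{KMS15}.

Section~\ref{S:2} establishes the energy balance at each scale. Section~\ref{S:3} contains the inequalities for nonnegative functions, which are applied in Section~\ref{S:4} to prove that the dissipation of $\E_s$ is positive. Both theorems are proved in Section~\ref{S:5}.

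\begin{rem}
\begin{enumerate}
\item For $\bG=0$, the dependence on $M$ and $t$ in \eqref{smooth} and \eqref{Linf} is that of the source type solution to \eqref{TFE} with $n=1$, see \cite{FB97,SH88}, and is thus optimal. The Hessian of this solution jumps across the contact line, so that \eqref{Lia} fails for $s\in[1/2,1)$. The number $s_0$ given by the proof is small, and we do not obtain boundedness for $d\ge3$.
\item No sign is imposed on $\bG$. The case $a<b$ in \eqref{Muskat}, in which the heavier fluid lies on top, is therefore included.
\item By Theorem~\ref{MT2}, the wetted regions of a weak solution to \eqref{Muskat} are open in $(0,\infty)\times\R^2$. It then follows from \eqref{W2} that $\nabla\Delta(Af+Bg)$ and $\nabla\Delta(f+g)$ are locally square integrable in $\{f>0\}$ and $\{g>0\}$, respectively, and that the fluxes are given there by the expressions in \eqref{Muskat}.
\item Any number of layers is allowed. If the capillary energy is $\frac12\sum_k\sigma_k\|\nabla(u_1+\dots+u_k)\|_2^2$ with $\sigma_k>0$, then $\bA$ has positive entries, and $\bA^{-1}$ is the matrix of the quadratic form $\sum_k(y_k-y_{k+1})^2/\sigma_k$, where $y_{N+1}=0$. Its off-diagonal entries are nonpositive, and \eqref{dom} holds after replacing $u_i$ by $\big(\sum_j\bA_{ij}\big)u_i$.
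\end{enumerate}
\end{rem}

In what follows, function spaces and spatial integrals are over $\R^d$, and $\|\cdot\|_m$ is the norm of $L_m$ for scalar or vector valued functions. The letter $C$ denotes positive constants depending only on $d$, $N$, $\bA$, and $\kappa$. They do not depend on $s$ or $\bG$. For $v\ge0$, we put $J(v):=|\nabla v|^2/v$ on $\{v>0\}$ and $J(v):=0$ elsewhere. We fix an even nonnegative $\eta\in C_0^\infty$ with integral one and set $\chi:=\eta*\eta$. For a kernel $k$ and $\e>0$, we write $k_\e:=\e^{-d}k(\cdot/\e)$. The classical inequalities that we use are listed in the appendix.

\section{The energy balance at a given scale}\label{S:2}

Let $\cA$ be the set of all $u\in H^2(\R^d;\R^N)$ with nonnegative components for which there are vector fields $\omega_i\in L_2$, vanishing a.e.\ on $\{u_i=0\}$, such that
\begin{equation}\label{omega}
\nabla(u_ip_i)-p_i\nabla u_i=\sqrt{u_i}\,\omega_i\quad\text{in }\cD'(\R^d),\qquad 1\le i\le N,
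\end{equation}
where $p=-\bA\Delta u$. The field $\omega_i$ is unique and plays the role of $\sqrt{u_i}\nabla p_i$. We write $\omega=(\omega_1,\dots,\omega_N)$.

\begin{lemma}\label{L:Bernis}
Every $u\in\cA$ belongs to $W^2_3$ and satisfies $\|D^2u\|_3^3\le C\|\omega\|_2^2$.
\end{lemma}

\begin{proof}
Let $\phi\in C^1(\R)$ be odd and nondecreasing, with compactly supported derivative. Let $\psi\in C^1(\R;[0,1])$ be equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\delta>0$, the map $(y,z)\mapsto\psi(y/\delta)\phi(z/y)$, extended by zero for $y\le0$, is $C^1$ with bounded derivatives. Since $u_ip_i\in W^1_{1,\rm loc}$ by \eqref{omega}, the chain rule shows that $\Phi:=\psi(u_i/\delta)\phi(p_i)$ belongs to $H^1$, with
\[
\nabla\Phi=\frac1\delta\,\psi'\Big(\frac{u_i}\delta\Big)\phi(p_i)\nabla u_i+\psi\Big(\frac{u_i}\delta\Big)\phi'(p_i)\frac{\omega_i}{\sqrt{u_i}}.
\]
We insert this formula in $-\int\Phi\,\Delta u_i\,dx=\int\nabla\Phi\cdot\nabla u_i\,dx$. The contribution of the first term is bounded by a multiple of $\int_{\{0<u_i<2\delta\}}J(u_i)|p_i|\,dx$. It vanishes as $\delta\to0$, because $J(u_i)\in L_2$ by Lemma~\ref{L:A2}. Moreover, $\Delta u_i=0$ a.e.\ on $\{u_i=0\}$. Letting $\delta\to0$, summing over $i$, and applying Lemma~\ref{L:A1} to $-\Delta u=\bA^{-1}p$, we get
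\begin{equation}\label{B1}
\lambda\sum_i\int p_i\phi(p_i)\,dx\le\sum_i\int\phi'(p_i)J(u_i)^{1/2}|\omega_i|\,dx.
\end{equation}

Suppose now that $p\in L_m$ for some $m\in[2,3)$. We choose $\phi'(y)=\min\{|y|^{(m-1)/2},(k-|y|)_+\}$ in \eqref{B1} and let $k\to\infty$. Since $\|J(u_i)\|_m\le C\|p\|_m$ by Lemma~\ref{L:A2}, monotone convergence and H\"older's inequality give
\[
\int|p|^{(m+3)/2}dx\le C\|\omega\|_2\Big(\sum_i\int|p_i|^{m-1}J(u_i)\,dx\Big)^{1/2}\le C\|\omega\|_2\Big(\int|p|^mdx\Big)^{1/2},
\]
with $C$ independent of $m$. Starting from $m=2$, we find that the integrals $I_k:=\int|p|^{3-2^{-k}}dx$ are finite and satisfy $I_{k+1}\le C\|\omega\|_2I_k^{1/2}$. Hence $\limsup I_k\le C^2\|\omega\|_2^2$, and Fatou's lemma yields $\|p\|_3^3\le C^2\|\omega\|_2^2$. We conclude with \eqref{CZ} and \eqref{GN}.
\end{proof}

This integrability is exactly what is needed to approximate $\omega_i$ by mollification.

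\begin{lemma}\label{L:moll}
For $u\in\cA$, we have $\|\sqrt{u_i}\,\nabla(\chi_\e*p_i)\|_2\le C\|\omega\|_2$ for all $\e>0$, and $\sqrt{u_i}\,\nabla(\chi_\e*p_i)\to\omega_i$ in $L_2$ as $\e\to0$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{L:Bernis} and~\ref{L:A2}, the function $v:=\sqrt{u_i}$ belongs to $W^1_6$ and $\|\nabla v\|_6\|p_i\|_3\le C\|p\|_3^{3/2}\le C\|\omega\|_2$. By \eqref{omega}, $u_ip_i\in W^1_{3/2}$. For $\delta>0$, the quotient $(v-\delta)_+/u_i$ is a Lipschitz function of $u_i$ which vanishes for small $u_i$, so it belongs to $W^1_3$. The product rule and \eqref{omega} then give
\[
\nabla\big((v-\delta)_+p_i\big)=p_i\nabla(v-\delta)_++\frac{(v-\delta)_+}{v}\,\omega_i.
\]
Letting $\delta\to0$, we obtain $\nabla(vp_i)=p_i\nabla v+\omega_i$. Consequently, $v\nabla(\chi_\e*p_i)=\chi_\e*\omega_i+Q_\e(v,p_i)$, where
\[
Q_\e(v,\varphi)(x):=\chi_\e*(\varphi\nabla v)(x)+\int\nabla\chi_\e(y)\big(v(x)-v(x-y)\big)\varphi(x-y)\,dy.
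\]
Minkowski's and H\"older's inequalities show that $\|Q_\e(v,\varphi)\|_2\le C\|\nabla v\|_6\|\varphi\|_3$. If $v$ and $\varphi$ are in $C_0^\infty$, then $Q_\e(v,\varphi)=v\nabla(\chi_\e*\varphi)-\chi_\e*(v\nabla\varphi)$ tends to zero in $L_2$. By density, the same is true for all $(v,\varphi)\in W^1_6\times L_3$, and the lemma follows.
\end{proof}

For $r>0$, the resolvent $S_r:=(1-r^2\Delta)^{-1}$ is the convolution with $K_r$, where $K$ is the Bessel kernel of order two. This kernel is positive and radial with integral one, and $\tilde K:=K+|\nabla K|$ is integrable with finite moments of all orders \cite[Chapter~V]{St70}. Thus $S_r$ is a contraction in each $L_m$, it maps $L_3$ into $W^2_3$, and
\begin{equation}\label{ker}
|S_r\varphi|+|r\nabla S_r\varphi|\le\tilde K_r*|\varphi|.
\end{equation}
Given $u\in\cA$, we set
\begin{equation}\label{defs}
\bar u_r:=S_ru,\quad \bar p_r:=S_rp,\quad q_r:=p-\bar p_r=-r^2\Delta\bar p_r,\quad \omega_{r,i}:=\omega_i-\sqrt{u_i}\,\nabla\bar p_{r,i}.
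\end{equation}
The field $\omega_{r,i}$ plays the role of $\sqrt{u_i}\nabla q_{r,i}$. Indeed, Lemma~\ref{L:moll} and \eqref{ker} imply that
\begin{equation}\label{appr}
\begin{gathered}
\sqrt{u_i}\,\nabla(\chi_\e*q_{r,i})\to\omega_{r,i}\quad\text{in $L_2$ as $\e\to0$},\\
\|\sqrt{u_i}\,\nabla(\chi_\e*q_{r,i})\|_2\le C\big(\|\omega\|_2+r^{-1}\|u\|_3^{1/2}\|p\|_3\big).
\end{gathered}
\end{equation}
Finally, the capillary energy carried by the scales below $r$ is
\[
\E^r(u):=\frac12\int\nabla u\cdot\bA\nabla(u-S_ru)\,dx\ge0.
\]

\begin{lemma}\label{L:bal}
Let $d\le3$ or $\bG=0$, and let $u$ be a weak solution to \eqref{Sys}. Then assertion $(i)$ of Theorem~\ref{MT1} holds. For a.e.\ $t>0$, $u(t)$ belongs to $\cA$, with $\omega_i=w_i-\sqrt{u_i}\,\nabla(\bG u)_i$, and
\begin{equation}\label{Bw}
\|D^2u\|_3^3\le C\big(\|w\|_2^2+\gamma^3\|u\|_3^3\big).
\end{equation}
Moreover, for $r>0$ and $0\le t_1<t_2$,
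\begin{equation}\label{bal}
\E^r(u(t_2))+\sum_i\kappa_i\int_{t_1}^{t_2}\!\!\int w_i\cdot\omega_{r,i}\,dx\,dt=\E^r(u(t_1)).
\end{equation}
\end{lemma}

\begin{proof}
If $d\le3$, then $\int u_i|\nabla u|^2dx\le\|u\|_4\|\nabla u\|_2\|\nabla u\|_4\le C\|u\|_{H^1}^2\|u\|_{H^2}$. In all cases, the field $\omega_i:=w_i-\sqrt{u_i}\,\nabla(\bG u)_i$ therefore belongs to $L_2((0,T)\times\R^d)$ for every $T>0$, and \eqref{W2} shows that $u(t)\in\cA$ for a.e.\ $t$. Lemma~\ref{L:Bernis}, \eqref{W1}, and \eqref{GN} give $u\in L_3(0,T;W^2_3)$ and
\[
\|D^2u\|_3^3\le C\|w\|_2^2+C\gamma^2\|u\|_3\|\nabla u\|_3^2\le C\|w\|_2^2+C\gamma^2\|u\|_3^2\|D^2u\|_3.
\]
Young's inequality yields \eqref{Bw}.

Since $\sqrt{u_i}\,w_i\in L_2(0,T;L_1)$, it follows from \eqref{W2} that $\eta_\e*u\in H^1(0,T;H^1)$. As $\eta$ is even and $\chi=\eta*\eta$, we have
\begin{align*}
\frac{d}{dt}\E^r(\eta_\e*u)&=-\sum_i\kappa_i\int w_i\cdot\sqrt{u_i}\,\nabla(\chi_\e*q_{r,i})\,dx,\\
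\frac{d}{dt}\E(\eta_\e*u)&=-\sum_i\kappa_i\int w_i\cdot\sqrt{u_i}\,\nabla\big(\chi_\e*(p_i+(\bG u)_i)\big)\,dx.
\end{align*}
We integrate over $(t_1,t_2)$ and let $\e\to0$. The left-hand sides converge because $u(t)\in H^1$ for every $t\ge0$, by \eqref{W1} and the continuity of $u$ in $L_2$. The right-hand sides converge by Lemma~\ref{L:moll}, \eqref{appr}, the regularity $u\in L_3(0,T;W^2_3)$, and dominated convergence. This proves \eqref{bal} and \eqref{EE}. Finally, $u$ is weakly continuous in $H^1$, and $t\mapsto\int\nabla u\cdot\bA\nabla u\,dx$ is continuous by \eqref{EE}. Hence $u\in C([0,\infty);H^1)$.
\end{proof}

\section{Second differences of nonnegative functions}\label{S:3}

For $h\in\R^d$, we write $\delta_hv:=v(\cdot+h)-v$ and $\delta_h^2v:=v(\cdot+h)-2v+v(\cdot-h)$. If $v\ge0$, then $\delta_h^2v\ge-2v$, and thus
\begin{equation}\label{abs}
|\delta_h^2v|\le2v+(\delta_h^2v-2v)_+.
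\end{equation}
The last term is present only where $v$ is small in comparison with its neighbouring values. We measure it by
\[
\Omega_v(h):=\big\|(\delta_h^2v-2v)_+\big\|_3.
\]
The next lemma says that $\Omega_v(h)$ decays faster than $|h|^2$, up to third differences.

\begin{lemma}\label{L:por}
Let $\vartheta:=16\,(16^3+6^3)^{-1/3}<1$. For all nonnegative $v\in L_3$ and $h\in\R^d$,
\[
\Omega_v(h)\le\frac\vartheta{16}\,\Omega_v(4h)+13\,\|\delta_h\delta_h^2v\|_3.
\]
\end{lemma}

\begin{proof}
Fix $x\in\R^d$ and put
\begin{gather*}
v_k:=v(x+kh),\qquad D_k:=v_{k+1}-2v_k+v_{k-1},\qquad\varphi_k:=(D_k-2v_k)_+,\\
\Phi:=\big(\delta_{4h}^2v(x)-2v_0\big)_+,\qquad e:=\sum_{k=-3}^2|D_{k+1}-D_k|.
\end{gather*}
Then $|D_k-D_l|\le e$ for $|k|,|l|\le3$. Since $\delta_{4h}^2v(x)=\sum_{|k|\le3}(4-|k|)D_k$ and the weights add up to $16$, we have
\begin{equation}\label{P1}
\Phi\ge16D_l-16e-2v_0,\qquad|l|\le3.
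\end{equation}
We claim that
\begin{equation}\label{P2}
16\varphi_0\le\Phi+16e,\qquad6\varphi_2\le\Phi+18e,\qquad\min\{\varphi_0,\varphi_2\}\le e.
\end{equation}
The first inequality follows from \eqref{P1} with $l=0$. For the second one, we may assume that $\varphi_2>0$, so that $2v_2<D_2$. As $v_3\ge0$ and $v_2\ge0$,
\[
v_1\le D_2+2v_2\le2D_2,\qquad v_0\le D_1+2v_1\le5D_2+e,
\]
and \eqref{P1} with $l=2$ gives $\Phi\ge6D_2-18e\ge6\varphi_2-18e$. For the third one, we may assume that $\varphi_0$ and $\varphi_2$ are positive. Since $v_0+v_2=D_1+2v_1\ge D_1$,
\[
\varphi_0+\varphi_2=D_0+D_2-2(v_0+v_2)\le D_0+D_2-2D_1\le2e.
\]
This proves \eqref{P2}, from which we deduce that
\[
\big((16\varphi_0)^3+(6\varphi_2)^3\big)^{1/3}\le\max\{16\varphi_0,6\varphi_2\}+\min\{16\varphi_0,6\varphi_2\}\le\Phi+34e.
\]
We now take $L_3$-norms with respect to $x$. Both $\varphi_0$ and $\varphi_2$ have norm $\Omega_v(h)$, the norm of $\Phi$ is $\Omega_v(4h)$, and $\|e\|_3\le6\|\delta_h\delta_h^2v\|_3$. The result follows, as $34\cdot6<13\cdot16$.
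\end{proof}

In the rest of this section and in the next one, $u\in\cA$ is fixed. With the notation \eqref{defs}, we introduce the bounded functions
\[
X(r):=\|q_r\|_3,\qquad Y(r):=\|r\nabla\bar p_r\|_3,\qquad\mu(r):=r^{-2}\sup_{|h|\le r}\sum_i\Omega_{u_i}(h)
\]
of $r>0$. Roughly speaking, $X(r)$ measures $D^2u$ at all scales below $r$, while $Y(r)$ measures it near the scale $r$ only. Since $u-\bar u_r=-r^2\Delta\bar u_r$, the inequality \eqref{CZ} gives
\begin{equation}\label{XY}
\|D^2(u-\bar u_r)\|_3\le CX(r),\qquad r\|D^3\bar u_r\|_3+r^{-1}\|\nabla(u-\bar u_r)\|_3\le CY(r).
\end{equation}
Given $s\in(0,1/4]$ and $r_0>0$, we define a finite measure $\nu$ on $(0,\infty)$ and the associated norm by
\[
d\nu(r):=\mathbf 1_{(r_0,\infty)}(r)\,r^{-1-2s}dr,\qquad[F]:=\Big(\int|F|^3d\nu\Big)^{1/3}.
\]
The cut-off $r_0$ only serves to make all integrals finite, and no constant depends on it. A change of variables shows that
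\begin{equation}\label{dil}
[F(L\,\cdot)]\le L^{2s/3}[F],\qquad L\ge1.
\end{equation}

\begin{lemma}\label{L:gain}
There is $s_1\in(0,1/4]$, depending only on $d$, $N$, and $\bA$, such that
\[
[Y]+[\mu]\le Cs^{1/3}[X],\qquad s\in(0,s_1].
\]
\end{lemma}

\begin{proof}
The linear map which sends $\varphi$ to the function $(x,\rho)\mapsto\rho\nabla S_\rho\varphi(x)$ is bounded from $L_m$ into $L_m(\R^d\times(0,\infty),dx\,d\rho/\rho)$ for $m=2$, by Plancherel's theorem, and for $m=\infty$, by \eqref{ker}. By the Riesz--Thorin theorem, it is bounded for $m=3$. Since $\nabla\bar p_\rho=\nabla S_\rho q_r+S_\rho\nabla\bar p_r$, we have $Y(\rho)\le\|\rho\nabla S_\rho q_r\|_3+(\rho/r)Y(r)$, and therefore
\[
\int_0^rY(\rho)^3\,\frac{d\rho}\rho\le C\big(X(r)^3+Y(r)^3\big).
\]
We integrate with respect to $\nu$ and note that $\nu((\rho,\infty))=\rho^{-2s}/(2s)$ for $\rho\ge r_0$. This gives $[Y]^3\le Cs([X]^3+[Y]^3)$, whence $[Y]\le Cs^{1/3}[X]$ for small $s$.

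Next, for $|h|\le r$, it follows from \eqref{XY} that
\[
\|\delta_h\delta_h^2u\|_3\le|h|^3\|D^3\bar u_r\|_3+4|h|\,\|\nabla(u-\bar u_r)\|_3\le Cr^2Y(r).
\]
Lemma~\ref{L:por} thus yields $\mu(r)\le\vartheta\mu(4r)+CY(r)$. By \eqref{dil}, $[\mu]\le\vartheta4^{2s/3}[\mu]+C[Y]$, and it remains to choose $s_1$ so small that $\vartheta4^{2s_1/3}<1$.
\end{proof}

We can now split the coefficients that will occur in Section~\ref{S:4} into a multiple of the mobility and a remainder.

\begin{lemma}\label{L:split}
Let $s\in(0,s_1]$. For each $r>0$ there are nonnegative functions $Z_r,\tilde Z_r\in L_3$ such that, a.e.\ in $\R^d$ and for all $i$,
\begin{align}
|\Delta u_i|+J(u_i)&\le Cr^{-2}u_i+Z_r,\label{S1}\\
r^{-2}\,\tilde K_r*u_i&\le Cr^{-2}u_i+\tilde Z_r.\label{S2}
\end{align}
Their norms $z(r):=\|Z_r\|_3$ and $\tilde z(r):=\|\tilde Z_r\|_3$ satisfy
\begin{equation}\label{S3}
[z]\le C[X],\qquad[\tilde z]\le Cs^{1/3}[X].
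\end{equation}
\end{lemma}

\begin{proof}
We use the directional maximal functions $\cM_{l,r}$ and $\cM_l$ defined in the appendix. Fix $i$ and a coordinate vector $e_l$, and write
\[
F:=\p_l^2u_i=F_1+F_2,\qquad F_1:=\p_l^2(u_i-\bar u_{r,i}),\qquad F_2:=\p_l^2\bar u_{r,i}.
\]
The function
\[
\bar F(x):=r^{-2}\delta^2_{re_l}u_i(x)=\int_{-1}^1(1-|\tau|)F(x+\tau re_l)\,d\tau
\]
is an average of $F$ over a segment. Hence, for $|\tau|\le r$,
\[
|F(x+\tau e_l)-\bar F(x)|\le|F_1(x+\tau e_l)|+2\cM_lF_1(x)+2r\cM_l(\p_lF_2)(x).
\]
Averaging in $\tau$ and estimating $|\bar F|$ by \eqref{abs}, we obtain
\[
\cM_{l,r}F\le2r^{-2}u_i+\Big\{r^{-2}(\delta_{re_l}^2u_i-2u_i)_++3\cM_lF_1+2r\cM_l(\p_lF_2)\Big\}.
\]
By the maximal theorem and \eqref{XY}, the $L_3$-norm of the term in braces is at most $C(\mu+X+Y)(r)$. Let $Z_r$ be nine times the sum of these terms over $i$ and $l$. Since $|F|\le\cM_{l,r}F$ a.e., the bound \eqref{S1} follows from \eqref{Gl}, and $[z]\le C[X]$ by Lemma~\ref{L:gain}.

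As $\tilde K$ is even,
\[
\tilde K_r*u_i=\int\tilde K(y)\Big(u_i+\frac12\,\delta_{ry}^2u_i\Big)dy\le2\|\tilde K\|_1u_i+\frac12\int\tilde K(y)(\delta_{ry}^2u_i-2u_i)_+\,dy.
\]
Thus \eqref{S2} holds with $\tilde Z_r:=r^{-2}\sum_i\int\tilde K(y)(\delta_{ry}^2u_i-2u_i)_+\,dy$. By Minkowski's inequality,
\[
\tilde z(r)\le\int\tilde K(y)(1+|y|)^2\mu\big((1+|y|)r\big)\,dy.
\]
Using it once more, together with \eqref{dil}, we find $[\tilde z]\le[\mu]\int\tilde K(y)(1+|y|)^3dy$. Lemma~\ref{L:gain} completes the proof.
\end{proof}

\section{Positivity of the dissipation}\label{S:4}

We keep the notation of Section~\ref{S:3} and define
\begin{gather*}
\cB(r):=\sum_i\kappa_i\int\omega_i\cdot\omega_{r,i}\,dx,\qquad
\cD(r):=\sum_i\int\big(|\omega_{r,i}|^2+r^{-2}u_iq_{r,i}^2\big)dx,\\
\Pi(r):=\sum_i\int|\Delta u_i|\,|r\nabla\bar p_{r,i}|^2dx.
\end{gather*}
These functions are bounded on $(r_0,\infty)$. By \eqref{bal}, $\cB(r)$ is the rate at which $\E^r$ is dissipated when $\bG=0$. We first compare it with $\cD(r)$ and the flux $\Pi(r)$.

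\begin{lemma}\label{L:id}
For $r>0$, we have $\cD(r)\le C\big(\cB(r)+C\,\Pi(r)\big)$.
\end{lemma}

\begin{proof}
Let $\varphi:=\chi_\e*\bar p_{r,i}$, so that $\chi_\e*q_{r,i}=-r^2\Delta\varphi$. The identity $\nabla\varphi\cdot\nabla\Delta\varphi=\frac12\Delta|\nabla\varphi|^2-|D^2\varphi|^2$ gives
\[
\int u_i\nabla\varphi\cdot\nabla(\chi_\e*q_{r,i})\,dx=r^2\int u_i|D^2\varphi|^2dx-\frac{r^2}2\int\Delta u_i\,|\nabla\varphi|^2dx.
\]
As $\e\to0$, $\varphi$ converges to $\bar p_{r,i}$ in $W^2_3$. By \eqref{appr}, the left-hand side converges to $\int(\omega_i-\omega_{r,i})\cdot\omega_{r,i}\,dx$. Hence
\[
\int\omega_i\cdot\omega_{r,i}\,dx=\int\big(|\omega_{r,i}|^2+r^2u_i|D^2\bar p_{r,i}|^2\big)dx-\frac12\int\Delta u_i\,|r\nabla\bar p_{r,i}|^2dx.
\]
It remains to note that $r^2|D^2\bar p_{r,i}|^2\ge r^2(\Delta\bar p_{r,i})^2/d=r^{-2}q_{r,i}^2/d$.
\end{proof}

The next result is the analogue of Lemma~\ref{L:Bernis} at the level of $\E_s$.

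\begin{lemma}\label{L:coer}
There is $s_2\in(0,s_1]$, depending only on $d$, $N$, and $\bA$, such that
\[
[X]^3\le C\int\cD\,d\nu,\qquad s\in(0,s_2].
\]
\end{lemma}

\begin{proof}
Fix $r>0$. For $\varphi:=\chi_\e*q_{r,i}$, we have
\[
-\int\Delta u_i\,\varphi|\varphi|\,dx=2\int|\varphi|\nabla u_i\cdot\nabla\varphi\,dx\le2\|\sqrt{u_i}\nabla\varphi\|_2\Big(\int J(u_i)\varphi^2dx\Big)^{1/2}.
\]
Since $J(u_i)\in L_3$, we may let $\e\to0$ by \eqref{appr}. We then sum over $i$, write $-\Delta u=\bA^{-1}q_r-\Delta\bar u_r$, and apply Lemma~\ref{L:A1} with $\phi(y)=y|y|$. This gives
\[
\lambda\sum_i\|q_{r,i}\|_3^3\le\sum_i\int|\Delta\bar u_{r,i}|\,q_{r,i}^2\,dx+2\,\cD(r)^{1/2}\Big(\sum_i\int J(u_i)q_{r,i}^2\,dx\Big)^{1/2}.
\]
By \eqref{ker} and \eqref{S2}, $|\Delta\bar u_{r,i}|=r^{-2}|\bar u_{r,i}-u_i|\le Cr^{-2}u_i+\tilde Z_r$. Using also \eqref{S1} and H\"older's inequality, we arrive at
\[
X^3\le C\cD+C\tilde zX^2+C\cD^{1/2}(zX^2)^{1/2}\quad\text{on }(0,\infty).
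\]
Integration with respect to $\nu$, H\"older's inequality, and \eqref{S3} yield
\[
[X]^3\le C\int\cD\,d\nu+Cs^{1/3}[X]^3+C\Big(\int\cD\,d\nu\Big)^{1/2}[X]^{3/2}.
\]
The claim follows for small $s$ from Young's inequality.
\end{proof}

We turn to the flux.

\begin{lemma}\label{L:flux}
For $s\in(0,s_2]$, we have $\displaystyle\int\Pi\,d\nu\le Cs^{4/9}\int\cD\,d\nu$.
\end{lemma}

\begin{proof}
For $\rho>0$, let $V_\rho:=\rho\nabla S_\rho q_\rho=(1-S_\rho)(\rho\nabla\bar p_\rho)$. The second expression shows that $\|V_\rho\|_3\le2Y(\rho)$. The first one and \eqref{ker} give $|V_{\rho,i}|^2\le C\tilde K_\rho*q_{\rho,i}^2$, so that, by \eqref{S2},
\begin{equation}\label{F1}
\rho^{-2}\sum_i\int u_i|V_{\rho,i}|^2dx\le C\rho^{-2}\sum_i\int(\tilde K_\rho*u_i)\,q_{\rho,i}^2\,dx\le C\big(\cD+\tilde zX^2\big)(\rho).
\end{equation}
Since $\rho\,\p_\rho S_\rho=-2S_\rho(1-S_\rho)$ and $\nabla\bar p_\rho\to0$ in $L_3$ as $\rho\to\infty$, we have
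\[
r\nabla\bar p_r=2\int_r^\infty\frac r\rho\,V_\rho\,\frac{d\rho}\rho,\qquad\text{hence}\qquad|r\nabla\bar p_{r,i}|^2\le4\int_r^\infty\frac r\rho\,|V_{\rho,i}|^2\,\frac{d\rho}\rho
\]
by Jensen's inequality. As $s\le1/4$, we also have $\int_0^\rho(r/\rho)\,r^{-1-2s}dr\le2\rho^{-2s}$. Fubini's theorem thus gives
\[
\int\Pi\,d\nu\le8\int\sum_i\int|\Delta u_i|\,|V_{\rho,i}|^2dx\,d\nu(\rho).
\]
Let $L\ge1$. We estimate $|\Delta u_i|$ by \eqref{S1} at the larger scale $L\rho$, and then use \eqref{F1}, \eqref{dil}, \eqref{S3}, and Lemma~\ref{L:gain}:
\begin{align*}
\int\Pi\,d\nu&\le CL^{-2}\Big(\int\cD\,d\nu+[\tilde z][X]^2\Big)+C[z(L\,\cdot)][Y]^2\\
&\le CL^{-2}\int\cD\,d\nu+C\big(L^{-2}+Ls^{2/3}\big)[X]^3.
\end{align*}
We conclude by Lemma~\ref{L:coer}, with the choice $L=s^{-2/9}$.
\end{proof}

The three lemmas combine to give the inequality on which Theorem~\ref{MT1} rests.

\begin{prop}\label{P:key}
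There is $s_0\in(0,1/4]$, depending only on $d$, $N$, $\bA$, and $\kappa$, such that, for all $u\in\cA$, $s\in(0,s_0]$, and $r_0>0$,
\[
\int_{\{|h|>r_0\}}\frac{\|\delta_hD^2u\|_3^3}{|h|^{d+2s}}\,dh+\int\cD\,d\nu\le C\int\cB\,d\nu.
\]
\end{prop}

\begin{proof}
Lemmas~\ref{L:id} and~\ref{L:flux} give $\int\cD\,d\nu\le C\int\cB\,d\nu+Cs^{4/9}\int\cD\,d\nu$. The last term is finite and can be absorbed if $s_0\le s_2$ is small enough. Furthermore, \eqref{XY} with $r=|h|$ shows that $\|\delta_hD^2u\|_3\le C(X+Y)(|h|)$. The integral in $h$ is therefore at most $C([X]+[Y])^3$, which is bounded by $C\int\cD\,d\nu$ according to Lemmas~\ref{L:gain} and~\ref{L:coer}.
\end{proof}

It remains to control the effect of gravity.

\begin{lemma}\label{L:grav}
Let $u\in\cA$ and $\Gamma(r):=\sum_i\kappa_i\int\sqrt{u_i}\,\nabla(\bG u)_i\cdot\omega_{r,i}\,dx$. For $s\in(0,1/4]$,
\[
\Big(\int|\Gamma|\,d\nu\Big)^2\le\frac{C\gamma^s}s\,\big(\|D^2u\|_3^3+\gamma^3\|u\|_3^3\big)\int\cD\,d\nu.
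\]
\end{lemma}

\begin{proof}
On the one hand, H\"older's inequality and \eqref{GN} give
\[
\Gamma(r)^2\le C\gamma^2\|u\|_3\|\nabla u\|_3^2\,\cD(r)\le C\gamma^2\|u\|_3^2\|D^2u\|_3\,\cD(r).
\]
On the other hand, \eqref{appr} allows us to integrate by parts:
\[
\Gamma(r)=-\sum_i\kappa_i\int q_{r,i}\big(u_i\Delta(\bG u)_i+\nabla u_i\cdot\nabla(\bG u)_i\big)dx.
\]
Since $|\nabla u_i|^2=u_iJ(u_i)$ a.e.\ and $\sum_i\|\sqrt{u_i}\,q_{r,i}\|_2^2\le r^2\cD(r)$, it follows from Lemma~\ref{L:A2} and \eqref{GN} that
\begin{align*}
\Gamma(r)^2&\le C\gamma^2r^2\Big(\|u\|_3\|D^2u\|_3^2+\sum_i\|J(u_i)\|_3\|\nabla u\|_3^2\Big)\cD(r)\\
&\le C\gamma^2r^2\|u\|_3\|D^2u\|_3^2\,\cD(r).
\end{align*}
By Young's inequality, the two bounds imply
\[
\Gamma(r)^2\le C\min\{1,\gamma r^2\}\big(\|D^2u\|_3^3+\gamma^3\|u\|_3^3\big)\cD(r).
\]
As $\int\min\{1,\gamma r^2\}\,d\nu(r)\le\gamma^s/s$, the Cauchy--Schwarz inequality concludes the proof.
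\end{proof}

\section{Regularity of weak solutions}\label{S:5}

The functionals $\E^r$ and $\E_s$ are linked by Balakrishnan's formula for fractional powers. In Fourier variables, it is the identity
\[
|\xi|^{2s}=c_s\int_0^\infty\frac{r^2|\xi|^2}{1+r^2|\xi|^2}\,\frac{dr}{r^{1+2s}},\qquad c_s:=\frac{2\sin(\pi s)}\pi,
\]
and $s\le c_s\le2s$ for $s\in(0,1/4]$. By Plancherel's theorem,
\begin{equation}\label{Bal}
\E_s(u)=c_s\int_0^\infty\E^r(u)\,\frac{dr}{r^{1+2s}},\qquad u\in H^1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{MT1}]
Assertion $(i)$ is contained in Lemma~\ref{L:bal}. Let $s_0$ be given by Proposition~\ref{P:key}, and let $s\in(0,s_0]$.

\smallskip
We first prove $(ii)$. For a.e.\ $t$, we have $u(t)\in\cA$ and $\sum_i\kappa_i\int w_i\cdot\omega_{r,i}\,dx=\cB(r)+\Gamma(r)$. By \eqref{appr}, this quantity is bounded by an integrable function of time, uniformly in $r>r_0$. We may thus integrate \eqref{bal} with respect to $\nu$ and exchange the integrals. Proposition~\ref{P:key}, Lemma~\ref{L:grav}, and Young's inequality then give
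\begin{align*}
\int\E^r(u(t_2))\,d\nu(r)&+\frac1C\int_{t_1}^{t_2}\!\!\int_{\{|h|>r_0\}}\frac{\|\delta_hD^2u\|_3^3}{|h|^{d+2s}}\,dh\,dt\\
&\le\int\E^r(u(t_1))\,d\nu(r)+\frac{C\gamma^s}s\int_{t_1}^{t_2}\big(\|D^2u\|_3^3+\gamma^3\|u\|_3^3\big)dt.
\end{align*}
We multiply by $c_s$ and let $r_0\to0$. Monotone convergence and \eqref{Bal} yield \eqref{Lia}.

\smallskip
To prove $(iii)$, we fix $t>0$, set $R:=R(t)$, and rescale:
\begin{equation}\label{scal}
\tilde u(\tau,x):=\frac{R^d}M\,u\Big(t+\frac{R^{d+4}}M(\tau-1),Rx\Big),\qquad\tau\ge0.
\end{equation}
This is well defined because $R^{d+4}\le Mt$. The function $\tilde u$ is a weak solution to \eqref{Sys} with $R^2\bG$ in place of $\bG$, its mass is one, and $\E_s(u(t))=M^2R^{-d-2-2s}\E_s(\tilde u(1))$. Since $R^2\gamma\le1$, it suffices to show that
\begin{equation}\label{norm}
M=1\ \text{ and }\ \gamma\le1\quad\Longrightarrow\quad\E_s(u(1))\le C.
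\end{equation}

Assume that $M=1$ and $\gamma\le1$, and let $\Xi:=\|D^2u\|_3^3+\|u\|_3^3$. By \eqref{Bw} and \eqref{GN},
\begin{equation}\label{N1}
\Xi\le C\big(1+\|w\|_2^2\big)\quad\text{for a.e.\ }t>0.
\end{equation}
We use the interpolation inequality $\|v\|_{3/2}\le\|v\|_1^{1/2}\|v\|_3^{1/2}$ twice. First,
\[
|\E(u)|=\frac12\Big|\int u\cdot(p+\bG u)\,dx\Big|\le C\,\Xi^{1/2}.
\]
Second, $\|u-S_ru\|_1\le2$ and $\|u-S_ru\|_3\le\min\{r^2\|\Delta u\|_3,2\|u\|_3\}$, so that
\[
\E^r(u)=\frac12\int p\cdot(u-S_ru)\,dx\le C\min\{r,1\}\,\Xi^{1/2}.
\]
In view of \eqref{Bal} and $s\le1/4$, the latter bound gives
\begin{equation}\label{N2}
\E_s(u)\le C\,\Xi^{1/2}\quad\text{for a.e.\ }t>0.
\end{equation}
The former bound, \eqref{N1}, and \eqref{EE} show that the locally absolutely continuous function $e(t):=\E(u(t))$ satisfies $e'\le C-e^2/C$. By comparison, $e(1/2)\le C$, whatever the value of $e(0)$. Moreover, $e\ge\|u\|_{H^1}^2/C-C$ by \eqref{Nash}. Using \eqref{EE} again, we obtain
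\begin{equation}\label{N3}
\sup_{t\ge1/2}\|u(t)\|_{H^1}^2+\int_{1/2}^\infty\|w\|_2^2\,dt\le C.
\end{equation}
Thus $\int_{1/2}^1\Xi\,dt\le C$ by \eqref{N1}, and \eqref{N2} provides $t_1\in(1/2,1)$ with $\E_s(u(t_1))\le C$. The inequality \eqref{Lia} with $t_2=1$ now gives \eqref{norm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT2}]
Let $\alpha:=s_0$. By the scaling \eqref{scal} with $d=2$, and since $M/R(t)^2=\max\{M^{2/3}t^{-1/3},\gamma M\}$, it is enough to consider a weak solution with $M=1$ and $\gamma\le1$, and to show that
\begin{equation}\label{H1}
\|u(t)\|_\infty\le C,\qquad|u(t',y)-u(t,x)|\le C\big(|x-y|^\alpha+(t'-t)^{\alpha/5}\big)
\end{equation}
for $1\le t\le t'$ and $x,y\in\R^2$.

Applying \eqref{norm} to the time translates of $u$ and recalling \eqref{N3}, we see that $\|u(t)\|_{H^{1+\alpha}}\le C$ for every $t\ge1$. The embedding of $H^{1+\alpha}(\R^2)$ in $C^\alpha(\R^2)$ then gives \eqref{H1} for $t'=t$. For the time regularity, we may assume that $0<t'-t\le1$, and we follow the argument of \cite{BF90}. For $\rho>0$, it follows from \eqref{W2}, \eqref{N3}, and the boundedness of $u$ that
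\[
\big|\chi_\rho*u(t')(x)-\chi_\rho*u(t)(x)\big|\le C\|\nabla\chi_\rho\|_2\int_t^{t'}\|w\|_2\,d\tau\le C\rho^{-2}(t'-t)^{1/2}.
\]
Since $\|u(\tau)-\chi_\rho*u(\tau)\|_\infty\le C\rho^\alpha$ for $\tau\ge1$, the choice $\rho=(t'-t)^{1/5}$ yields
\[
|u(t',x)-u(t,x)|\le C\big(\rho^\alpha+\rho^{1/2}\big)\le C(t'-t)^{\alpha/5}.
\]
This proves \eqref{H1}. The assertion on \eqref{Muskat} follows from \eqref{dict}, in which $\bA$ and $\kappa$ depend only on $A$ and $B$.
\end{proof}

\appendix
\section{Auxiliary results}

We use three classical inequalities, which can be found in \cite{Ni59,St70}. The first one is the Calder\'on--Zygmund inequality: for $m\in[2,3]$ and $v\in H^2$ with $\Delta v\in L_m$,
\begin{equation}\label{CZ}
\|D^2v\|_m\le C\|\Delta v\|_m.
\end{equation}
Next, by the Gagliardo--Nirenberg and Young inequalities, a function $v\in L_m$, $m\in\{1,2\}$, with $D^2v\in L_3$ belongs to $W^2_3$ and satisfies
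\begin{equation}\label{GN}
\|\nabla v\|_3^2\le C\|v\|_3\|D^2v\|_3,\qquad\|v\|_3\le\delta\|D^2v\|_3+C_\delta\|v\|_m,\quad\delta>0.
\end{equation}
Similarly, for $v\in L_1\cap H^1$,
\begin{equation}\label{Nash}
\|v\|_2^2\le\delta\|\nabla v\|_2^2+C_\delta\|v\|_1^2,\quad\delta>0.
\end{equation}

The structural condition \eqref{dom} enters the proofs only through the following lemma.

\begin{lemma}\label{L:A1}
Let $\phi:\R\to\R$ be odd and nondecreasing. Then
\[
\sum_i(\bA^{-1}y)_i\,\phi(y_i)\ge\lambda\sum_iy_i\phi(y_i),\qquad y\in\R^N.
\]
\end{lemma}

\begin{proof}
Since $(|y_i|-|y_j|)(\phi(|y_i|)-\phi(|y_j|))\ge0$, we have
\[
|y_j\phi(y_i)|+|y_i\phi(y_j)|\le y_i\phi(y_i)+y_j\phi(y_j).
\]
By the symmetry of $(\beta_{ij})$, the off-diagonal terms $\beta_{ij}y_j\phi(y_i)$ therefore add up to at least $-\sum_i\sum_{j\ne i}|\beta_{ij}|\,y_i\phi(y_i)$. The claim follows from \eqref{dom}.
\end{proof}

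For $1\le l\le d$ and $r\in(0,\infty]$, let
\[
\cM_{l,r}F(x):=\sup_{0<\rho<r}\frac1{2\rho}\int_{-\rho}^\rho|F(x+\tau e_l)|\,d\tau,\qquad\cM_l:=\cM_{l,\infty}.
\]
By the Hardy--Littlewood theorem on lines, $\cM_l$ is bounded in $L_m$, uniformly for $m\in[2,3]$. The last lemma is a form of Glaeser's inequality \cite{Gl63}. It is essentially known, see \cite{LV95,MK86}, and we include the short proof.

\begin{lemma}\label{L:A2}
Let $v\in H^2$ be nonnegative and $r\in(0,\infty]$. Then
\begin{equation}\label{Gl}
J(v)\le4d\,r^{-2}v+8\sum_{l=1}^d\cM_{l,r}(\p_l^2v)\quad\text{a.e.\ in }\R^d.
\end{equation}
If $m\in[2,3]$ and $\Delta v\in L_m$, then $\|J(v)\|_m\le C\|\Delta v\|_m$. If $v\in W^2_3$, then $\sqrt v\in W^1_6$ and $4|\nabla\sqrt v|^2=J(v)$.
\end{lemma}

\begin{proof}
The restriction of $v$ to almost every line parallel to $e_l$ belongs to $H^2(\R)$. Let $x$ be a point of such a line with $v(x)>0$, and let $H:=\cM_{l,r}(\p_l^2v)(x)$. Taylor's formula and $v(x\pm\rho e_l)\ge0$ give
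\[
\rho\,|\p_lv(x)|\le v(x)+2\rho^2H,\qquad0<\rho<r.
\]
Letting $\rho$ tend to $\min\{r,\sqrt{v(x)/(2H)}\}$, we obtain $|\p_lv(x)|^2/v(x)\le\max\{4r^{-2}v(x),8H\}$, whence \eqref{Gl}. The second assertion follows from \eqref{Gl} with $r=\infty$ and \eqref{CZ}. For the last one, we note that $\nabla v=0$ a.e.\ on $\{v=0\}$. The functions $\sqrt{v+\delta}-\sqrt\delta$ thus have gradients bounded by $\frac12J(v)^{1/2}\in L_6$, and they converge to $\sqrt v$ in $W^1_6$ as $\delta\to0$ by dominated convergence.
\end{proof}

\end{document}
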